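\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{THEOREM}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\subs}[1]{\par\medskip\refstepcounter{equation}\noindent{\bf(\theequation)\quad #1.}\ }
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\z}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathfrak C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathbb V}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}

\begin{document}
\noindent{\Large\bf Commuting nilpotent pairs and the modality\\[.5ex] of Borel subgroups}
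\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\Bbbk$. Fix a Borel subgroup $B=TU$, let $\uu$ be the Lie algebra of $U$, and set
\[
\C(\uu)=\{(x,y)\in\uu\times\uu\mid [x,y]=0\},\qquad \kappa(\g)=\dim\C(\uu)-\dim\uu .
\]
In characteristic zero, $\kappa(\g)$ is the {\it modality\/} of $U$ on $\uu$, i.e., the largest number of parameters on which a family of $U$-orbits depends. For $G=GL_n$ in positive characteristic, it governs the number $k(U_n(q))$ of conjugacy classes in the unitriangular group over $\mathbb F_q$.

The problem of finding this number goes back to G.\,Higman \cite{Hi}, who placed $\log_q k(U_n(q))$ between $n^2/12$ and $n^2/4$, up to terms of lower order. The best upper bound known to us is A.\,Soffer's, with the constant $7/64$ \cite{So}, and Higman's lower bound is expected to be the truth. For $n\le16$, computer calculations show that $k(U_n(q))$ is a polynomial in $q$ of degree $\fl{n(n+6)/12}$, see \cite{VA,PS}. For other simple groups, the modality of $B$ on $\uu$ was studied by B\"urgstein and Hesselink \cite{BH}, and G.\,R\"ohrle found lower bounds that are quadratic in the rank \cite{Ro}. Exact values were computed by Goodwin, Mosch and R\"ohrle in rank at most $8$, with the exception of ${\bf E}_8$ \cite{GMR}. As far as we know, the answer was not known for any infinite series.

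We determine $\kappa(\g)$ and the modality of $B$ for every simple Lie algebra in characteristic zero. For the classical series,
\[
\kappa(\gl_n)=\fl{\frac{n(n+6)}{12}},\quad
\kappa({\bf B}_n)=\kappa({\bf C}_n)=\fl{\frac{n(n+5)}{6}},\quad
\kappa({\bf D}_n)=\fl{\frac{n(n+4)}{6}},
\]
and $\kappa({\bf E}_8)=28$. The first formula holds in every characteristic $p\ge7$ as well, with no restriction on $n$. For these $p$ it follows that $k(U_n(q))$ equals $q^{\fl{n(n+6)/12}}$ up to a factor bounded in terms of $n$ alone. The results are collected in Theorem~\ref{MAIN} and Corollaries \ref{borel} and \ref{higman}.

The method has features in common with the classification of principal nilpotent pairs due to Elashvili and Panyushev \cite{EP}. They grade the centralizer of a pair by a characteristic, discard the pair if this grading has a non-positive piece, and read off the remaining cases from the tautological representation. We work with a general point $(e,y)$ of a component of $\C(\uu)$. Since no element $e+ty$ lies in a larger orbit than $e$, the element $y$ has no component of degree $0$ for the characteristic of $e$. Moreover, its component of degree $1$ is positive for a second grading, and this confines it to an isotropic subvariety. Together with the dimension formula for Springer fibres, these two facts give an upper bound which turns out to be exact.

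Several ingredients have appeared before. Moving a commuting pair inside its pencil is a device of Baranovsky \cite{Ba} and Premet \cite{Pr}. The role of degrees $0$ and $1$ in producing larger orbits was found by Panyushev \cite{Pa}. The isotropy argument is modelled on those of Lusztig \cite{Lu} and Ginzburg \cite{Gi}, and sorting commuting pairs in $U_n(q)$ by Jordan type is also the starting point of \cite{So}.

Section 1 contains the general estimate. In section 2 we exhibit large families of commuting pairs. Section 3 shows, series by series, that there are no larger ones. Section 4 deals with the modality of $B$ and with conjugacy classes over finite fields.

\medskip\noindent{\bf Notation.} The characteristic of $\Bbbk$ is zero, except that it is arbitrary for $G=GL_n$ unless otherwise stated. We write $\z(e)$ for the centralizer of $e$ in $\g$ and $\rk\g$ for $\dim T$. If an algebraic group $H$ acts on a variety $X$, then $\md(H:X)=\max_j(\dim X_j-j)$, where $X_j$ is the union of the orbits of dimension $j$. The tautological module of a classical Lie algebra is denoted by $\V$.

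\section{Preliminaries on commuting nilpotent pairs}

Let $e\in\g$ be nilpotent, and let $\mathcal B_e$ be the variety of Borel subalgebras containing $e$. We use the finiteness of the number of nilpotent orbits and the formula
\begin{equation}\label{springer}
\dim\mathcal B_e=\tfrac12(\dim\z(e)-\rk\g),
\end{equation}
see \cite{Sp}. Define
\[
\Y(e)=\{y\in\z(e)\mid e+ty\in\overline{G{\cdot}e}\ \text{ for all }t\in\Bbbk\}.
\]

\begin{lemma}\label{pencil}
There is a nilpotent $e\in\g$ such that
\[
\kappa(\g)\le \tfrac12\rk\g+\tfrac12\dim\z(e)-\codim_{\z(e)}\Y(e).
\]
\end{lemma}

\begin{proof}
Let $C$ be an irreducible component of $\C(\uu)$ of maximal dimension. It is stable under the connected group $B$, and also under the additive group acting by $(x,y)\mapsto(x+ty,y)$. There is a nilpotent orbit $O=G{\cdot}e$ such that $C^\circ=\{(x,y)\in C\mid x\in O\}$ is dense and open in $C$. Then $x\in\overline O$ for all $(x,y)\in C$. Hence $y\in\Y(x)$ for all $(x,y)\in C^\circ$.

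It follows that $G\times_BC^\circ$ maps injectively to the variety of triples $(x,\mathfrak b',y)$ with $x\in O$, $\mathfrak b'\in\mathcal B_x$ and $y\in\Y(x)$. Therefore
\[
\dim C+\dim\uu\le\dim O+\dim\mathcal B_e+\dim\Y(e).
\]
By \eqref{springer}, $\dim O=2\dim\uu-2\dim\mathcal B_e$. Thus $\kappa(\g)\le\dim\Y(e)-\dim\mathcal B_e$, and it remains to use \eqref{springer} again.
\end{proof}

In the rest of this section, $\g$ is semisimple and $\operatorname{char}\Bbbk=0$. Include $e$ in an $\mathfrak{sl}_2$-triple $(e,h,f)$, taking $h=f=0$ if $e=0$. The eigenvalues of $\ad h$ define gradings $\g=\bigoplus\g_j$ and $\z(e)=\bigoplus_{j\ge0}\z_j$. The representation theory of $\mathfrak{sl}_2$ shows that $\ad e$ is injective on $\g_j$ for $j<0$, and that $\z(e)\cap[\g,e]=\bigoplus_{j\ge1}\z_j$. Put
\[
\Lambda=\{y\in\z_1\mid [y,[f,y]]=0\}.
\]

\begin{lemma}\label{positive}
Let $y=\sum y_j\in\Y(e)$, where $y_j\in\z_j$. Then $y_0=0$ and $y_1\in\Lambda$.
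\end{lemma}

\begin{proof}
The orbit $G{\cdot}e$ is open in its closure, and the orbit map is smooth. Hence the line $e+ty$ lifts to $G$ modulo $t^3$. That is, $e+ty\equiv\exp(ta+t^2b){\cdot}e\pmod{t^3}$ for some $a,b\in\g$. The coefficients of $t$ and $t^2$ give
\[
y=[a,e],\qquad [a,y]\in[\g,e].
\]
The first relation implies that $y_0=0$. It also shows that $a$ has no components of degree less than $-1$, and that $a_{-1}=-[f,y_1]$, because $[e,[f,y_1]]=y_1$. Thus the component of degree $0$ of $[a,y]$ is $[y_1,[f,y_1]]$. By the second relation, it lies in $[\g,e]$. Its bracket with $e$ is $[y_1,y_1]=0$, so it also lies in $\z_0$. Therefore it is zero.
\end{proof}

\begin{lemma}\label{isotropic}
$\dim\Lambda\le\frac12\dim\z_1$.
\end{lemma}

\begin{proof}
Let $H\subset G$ be the image of $SL_2$ determined by the triple, and let $Z$ be the identity component of its centralizer. Then $Z$ is reductive with Lie algebra $\z_0$, and $\Lambda$ is $Z$-stable.

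1. We first construct the second grading. Let $0\ne y\in\Lambda$. The space $\mathfrak a=\langle y,[f,y]\rangle$ is a simple two-dimensional $H$-module and a commutative subalgebra. Its non-zero elements are $H$-conjugate to $y$, hence nilpotent. So $\exp\mathfrak a$ is a connected unipotent group normalized by $H$. By the Borel--Tits theorem \cite{BT}, there is a parabolic subgroup $P$ that contains the normalizer of $\exp\mathfrak a$ and whose unipotent radical contains $\exp\mathfrak a$. Being reductive, $H$ lies in a Levi subgroup $L$ of $P$. Choose a central cocharacter $\nu$ of $L$ that defines $P$. Then $\nu$ is a cocharacter of $Z$, and $y$ belongs to the sum $W_\nu$ of the positive weight spaces of $\nu$ in $\z_1$.

Fix a maximal torus of $Z$. Its cocharacters give only finitely many subspaces $W_\nu$, and $\Lambda$ is the union of the corresponding sets $Z{\cdot}(\Lambda\cap W_\nu)$.

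2. Let $(\ ,\ )$ be the Killing form. The formula $\omega(y,y')=(f,[y,y'])=([f,y],y')$ defines a $Z$-invariant alternating form on $\z_1$. It is non-degenerate, since the Killing form is non-degenerate on the sum of all two-dimensional simple $H$-submodules of $\g$. Each $W_\nu$ is isotropic. For $\xi\in\z_0$, the quadratic function
\[
\mu_\xi(y)=\omega([\xi,y],y)=-(\xi,[y,[f,y]])
\]
vanishes on $\Lambda$, and its differential at $y$ is $2\omega([\xi,y],\,\cdot\,)$.

Let $S$ be an irreducible component of $\Lambda\cap W_\nu$ and $y$ a general point of $S$. By generic smoothness, $\dim Z{\cdot}S$ equals the dimension of $R=[\z_0,y]+T_yS$. All the $\mu_\xi$ vanish on $Z{\cdot}S$, so $\omega([\z_0,y],R)=0$. Also $\omega(T_yS,T_yS)=0$, because $S\subset W_\nu$. Hence $R$ is isotropic and $\dim Z{\cdot}S\le\frac12\dim\z_1$.
\end{proof}

The three lemmas together give the following estimate.

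\begin{prop}\label{general}
Set $\varphi(e)=\frac12\dim\z(e)-\dim\z_0-\frac12\dim\z_1$. Then
\[
\kappa(\g)\le\tfrac12\rk\g+\max_e\varphi(e),
\]
where $e$ runs over the nilpotent elements of $\g$.
\end{prop}

\section{Examples of large families of commuting pairs}

The families in this section are of the kind used by Higman \cite{Hi} and R\"ohrle \cite{Ro}. We write them out because the exact values are needed.

\subs{Gradings}\label{gradings}
Let $\g=\bigoplus_{i\in\mathbb Z}\g(i)$ be the grading defined by assigning non-negative integers to the simple roots. Consider the integer
\[
\psi=\dim\g(1)-\dim(\uu\cap\g(0))=\tfrac12\rk\g+\dim\g(1)-\tfrac12\dim\g(0).
\]
The commuting pairs in $\g({\ge}1)$ form the zero fibre of a map $\g({\ge}1)\times\g({\ge}1)\to\g({\ge}2)$. This fibre has dimension at least $\dim\g({\ge}1)+\dim\g(1)=\dim\uu+\psi$. Hence
\[
\kappa(\g)\ge\psi .
\]
For a classical algebra, any grading of $\V$ compatible with the bilinear form, if there is one, gives such a grading after conjugation.

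\begin{prop}[series {\bf A}]\label{exA}
The algebra $\gl_n$ has a grading with $\psi=\fl{n(n+6)/12}$.
\end{prop}

\begin{proof}
Write $n=6k+r$ with $0\le r\le5$. Let $(d_1,\dots,d_5)$ be obtained from $(k,2k,2k,k,0)$ by adding $1$ to the first $r$ entries, and grade $\V$ so that $\dim\V(i)=d_i$. Then $\psi=\frac n2+\sum d_id_{i+1}-\frac12\sum d_i^2$. For $r=0$ this gives $12\psi=n(n+6)$. For $r\ge1$,
\[
\psi=\tfrac n2+3k^2+kr+\tfrac r2-1,\qquad 12\psi=n(n+6)-(r^2-6r+12).
\]
The last bracket is one of $3,4,7$. Since $\psi$ is an integer, the claim follows.
\end{proof}

\begin{prop}[series {\bf B} and {\bf D}]\label{exBD}
The algebra $\mathfrak{so}_{2n+1}$ has a grading with $\psi=\fl{n(n+5)/6}$, and $\mathfrak{so}_{2n}$ has one with $\psi=\fl{n(n+4)/6}$.
\end{prop}

\begin{proof}
Let $N=\dim\V$. Take $\dim\V(0)=a$, $\dim\V(\pm1)=b$ and $\dim\V(\pm2)=c$, where $a+2b+2c=N$. Then $\g(0)=\mathfrak{so}_a\oplus\gl_b\oplus\gl_c$ and $\dim\g(1)=ab+bc$. With $u=N-3(b+c)$ we obtain
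\[
24\psi=12n+N^2+2N-3(N-4b)^2-4u(u-1).
\]
Choose $b=\fl{(N+1)/4}$ and $b+c=\fl{(N+1)/3}$. Then $4u(u-1)$ is $0$ or $8$. For $N=2n+1$ we have $|N-4b|=1$, so $4n(n+5)-24\psi$ is $0$ or $8$. For $N=2n$ we have $|N-4b|\le2$, so $0\le4n(n+4)-24\psi\le20$.
\end{proof}

\begin{prop}[series {\bf C}]\label{exC}
The algebra $\mathfrak{sp}_{2n}$ has a grading with $\psi=\fl{n(n+5)/6}$.
\end{prop}

\begin{proof}
Take $\dim\V(\pm\frac12)=a$ and $\dim\V(\pm\frac32)=b$, where $a+b=n$. Then $\g(0)=\gl_a\oplus\gl_b$ and $\dim\g(1)=\frac12a(a+1)+ab$. Hence
\[
24\psi=4n(n+5)+1-(6b-2n+1)^2 .
\]
For $b=\fl{(n+1)/3}$ the square is $1$ or $9$.
\end{proof}

\subs{The exceptional algebras}\label{exE}
Give degree $1$ to the simple root $\alpha$ in the table (Bourbaki numbering) and degree $0$ to the others.
\[
\begin{array}{c|ccccc}
\g&{\bf G}_2&{\bf F}_4&{\bf E}_6&{\bf E}_7&{\bf E}_8\\ \hline
\alpha&\alpha_2&\alpha_2&\alpha_4&\alpha_5&\alpha_2\\
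\dim\g(0)&4&12&20&33&64\\
\dim\g(1)&4&12&18&30&56\\
\psi&3&8&11&17&28
\end{array}
\]

\section{The dimension of the commuting variety}

We now show that no component of $\C(\uu)$ has larger dimension than the families just constructed.

\subs{Plan of the argument}\label{plan}
For the orthogonal, symplectic and exceptional algebras we bound $\varphi(e)$ and apply Proposition~\ref{general}. For $\gl_n$ we return to Lemma~\ref{pencil} and describe $\Y(e)$ directly on $\V$. This allows positive characteristic, because only short Jordan blocks have to be examined.

All classical cases rest on one identity. Suppose that $e$ has $m_i$ Jordan blocks of size $i$ on $\V$, so that $N=\dim\V=\sum im_i$. Put
\[
F=\frac12\sum_{i,j}\min(i,j)\,m_im_j-\sum_{i\le5}m_i^2-\sum_{i\le4}m_im_{i+1},
\]
and let $\alpha=m_1-m_5$, $\beta=m_2-m_4$, $\gamma=m_1-m_3+m_5$. Then
\begin{equation}\label{squares}
N^2-12F=4(\alpha^2+\alpha\beta+\beta^2)+3\gamma^2+\sum_{\max(i,j)\ge6}\min(i,j)\bigl(\max(i,j)-6\bigr)m_im_j .
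\end{equation}
Indeed, $ij-6\min(i,j)=\min(i,j)(\max(i,j)-6)$, and on the variables $m_1,\dots,m_5$ both sides have the matrix
\[
\begin{pmatrix}7&2&-3&-2&-1\\2&4&0&-4&-2\\-3&0&3&0&-3\\-2&-4&0&4&2\\-1&-2&-3&2&7\end{pmatrix}.
\]
Each of the three summands on the right of \eqref{squares} is non-negative.

\subs{The case $\g=\gl_n$, in characteristic $0$ or $p\ge7$}\label{caseA}
Write $\V=\bigoplus_iV_i\otimes\Bbbk[x]/(x^i)$, where $\dim V_i=m_i$ and $e$ is multiplication by $x$. Call the $i$-th summand the $i$-th {\it block}, and give its subspace $V_i\otimes x^k$ the degree $2k+1-i$. Then $e$ has degree $2$. The centralizer $\z(e)=\operatorname{End}_{\Bbbk[x]}\V$ has dimension $\sum\min(i,j)m_im_j$ and is non-negatively graded. In particular, $\ad e$ is injective in negative degrees.

We have $\z_0=\bigoplus\gl(V_i)$. An element $y_1\in\z_1$ is a collection of linear maps $A_i:V_i\to V_{i+1}$ and $B_i:V_{i+1}\to V_i$, acting on the $i$-th block by
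\[
y_1(v\otimes x^k)=A_iv\otimes x^{k+1}+B_{i-1}v\otimes x^k .
\]

Let $y=\sum y_j\in\Y(e)$. Orbit maps for $GL_n$ are smooth in every characteristic. So there is $g=1+ta+t^2b$ with $(e+ty)g\equiv ge\pmod{t^3}$, that is,
\[
y=[a,e],\qquad ya=[b,e].
\]
Consequently,
\begin{equation}\label{traces}
\tr(\xi y)=0\quad\text{and}\quad\tr(\xi ya)=0\qquad\text{for all }\xi\in\z_0 .
\end{equation}

{\bf I.} Take $\xi\in\gl(V_i)$. The first equation says that $i\,\tr_{V_i}(\xi y_0)=0$. Hence $y_0$ vanishes on the $i$-th block for all $i\le6$.

{\bf II.} Since $\ad e$ is injective in negative degrees, $a$ has no components of degree less than $-2$. For the same reason, $a_{-2}$ vanishes on the blocks with $i\le6$, and $a_{-1}$ is the unique operator of degree $-1$ with $[a_{-1},e]=y_1$. One checks that on the $i$-th block it is given by
\[
a_{-1}(v\otimes x^k)=-(i-k)\,A_iv\otimes x^k+k\,B_{i-1}v\otimes x^{k-1}.
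\]
The component of degree $0$ of $ya$ is $y_0a_0+y_1a_{-1}+y_2a_{-2}$. If $\xi\in\gl(V_i)$ and $i\le5$, then $\xi y_0=0$ and $a_{-2}\xi=0$. Thus the second equation in \eqref{traces} becomes $\tr(\xi y_1a_{-1})=0$. Summing over $k=0,\dots,i-1$, we obtain
\[
\tbinom{i+1}2B_iA_i=\tbinom i2A_{i-1}B_{i-1}\qquad(1\le i\le5).
\]
The numbers $\binom{i+1}2=1,3,6,10,15$ are invertible in $\Bbbk$. In terms of $B_i'=\binom{i+1}2B_i$, the relations are
\begin{equation}\label{preproj}
B_i'A_i=A_{i-1}B_{i-1}'\qquad(1\le i\le5),
\end{equation}
where $A_0=B_0'=0$.

{\bf III.} We count the solutions $(A_i,B_i')_{i\le5}$ of \eqref{preproj}. The tuples $A=(A_1,\dots,A_5)$ form a space of dimension $s=\sum_{i\le5}m_im_{i+1}$, and the tuples $B'$ form the dual space. The group $\prod_{i\le6}GL(V_i)$ has finitely many orbits on the tuples $A$, since these are representations of a quiver of type ${\bf A}_6$, and its orbit maps are smooth. Equations \eqref{preproj} say that $B'$ annihilates $\bigl(\bigoplus_{i\le5}\gl(V_i)\bigr){\cdot}A$. If the orbit of $A$ has dimension $d$, this subspace has dimension at least $d-m_6^2$. So the solutions lying over this orbit form a set of dimension at most $d+(s-d+m_6^2)$. Therefore the solution set has codimension at least $s-m_6^2$.

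Steps I and III concern different graded components of $y$. Hence
\[
\codim_{\z(e)}\Y(e)\ \ge\ \sum_{i\le6}m_i^2+s-m_6^2\ \ge\ \sum_{i\le5}m_i^2+\sum_{i\le4}m_im_{i+1}.
\]
By Lemma~\ref{pencil} and \eqref{squares}, $\kappa(\gl_n)\le\frac n2+\max F\le n(n+6)/12$.

\subs{The case $\g=\mathfrak{so}_N$}\label{caseBD}
Let $o$ and $v$ be the numbers of Jordan blocks of $e$ of odd and of even size. Put $\varepsilon=1$ for $\mathfrak{so}_N$ and $\varepsilon=-1$ for $\mathfrak{sp}_N$. Decomposing $\bigwedge^2\V$ or $S^2\V$ under $\mathfrak{sl}_2$ gives the standard formulae (cf.\ \cite[6.1]{CM})
\begin{gather*}
2\dim\z(e)=\sum_{i,j}\min(i,j)m_im_j-\varepsilon o,\\
2\dim\z_0=\sum_im_i^2-\varepsilon(o-v),\qquad \dim\z_1=\sum_im_im_{i+1}.
\end{gather*}
Thus $2\varphi(e)\le F+\varepsilon(\frac o2-v)$, and by \eqref{squares},
\begin{equation}\label{phi}
24\varphi(e)\le N^2-4(\alpha^2+\alpha\beta+\beta^2)+\varepsilon(6o-12v).
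\end{equation}
The integer $\alpha^2+\alpha\beta+\beta^2$ is at least $\frac34\alpha^2$, hence at least $\alpha$. By symmetry it is also at least $\beta$.

Now let $\varepsilon=1$. Comparing the coefficients of each $m_i$, we see that $6o-12v\le2N+4\alpha$. Therefore $24\varphi(e)\le N^2+2N$, and Proposition~\ref{general} gives
\[
24\,\kappa(\mathfrak{so}_{2n})\le4n(n+4),\qquad 24\,\kappa(\mathfrak{so}_{2n+1})\le4n(n+5)+3 .
\]
Since $\kappa$ is an integer, the summand $3$ may be dropped.

\subs{The case $\g=\mathfrak{sp}_{2n}$}\label{caseC}
Here $\varepsilon=-1$, and comparison of coefficients gives $12v-6o\le4N+4\beta$. By \eqref{phi}, $24\varphi(e)\le N^2+4N$. Hence $24\,\kappa(\mathfrak{sp}_{2n})\le4n(n+5)$.

\subs{The exceptional algebras}\label{caseE}
Since $\C(\uu)$ is defined over $\mathbb Q$, we may assume that $\Bbbk=\mathbb C$. Let $g_m$ be the automorphism $\exp(\frac{2\pi\sqrt{-1}}m\ad h)$ of $\g$, and let $t_m$ be its trace. We claim that
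\begin{equation}\label{charineq}
12\varphi(e)\le\dim\g-(3t_6+t_3+3t_4).
\end{equation}
It suffices to compare the contributions of a simple $\mathfrak{sl}_2$-summand of $\g$ of dimension $d$. To the left side it contributes $-6$ if $d=1$, $0$ if $d=2$, and $6$ if $d\ge3$. Its other contributions are as follows.
\[
\begin{array}{c|rrrrrrrrrrrr}
d&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
t_6&1&1&0&-1&-1&0&1&1&0&-1&-1&0\\
t_3&1&-1&0&1&-1&0&1&-1&0&1&-1&0\\
t_4&1&0&-1&0&1&0&-1&0&1&0&-1&0\\ \hline
\text{right side}&-6&0&6&6&6&6&6&6&6&12&18&12
\end{array}
\]
The three middle rows have period $12$. So for $d\ge13$ the contribution to the right side is at least $d-7\ge6$, and \eqref{charineq} follows. The summand contributes $(-1)^{d-1}d$ to $t_2$, so the table also shows that
\[
t_6\equiv t_3\pmod2,\qquad t_6\equiv t_2\pmod 3.
\]

We use two known facts. By a theorem of Serre \cite{Se}, the trace of an element of a compact simple group in the adjoint representation is at least $-\rk\g$, and for ${\bf E}_6$ it is at least $-3$. This applies to each $g_m$, which has finite order. Secondly, the classification of inner automorphisms of orders $2$ and $3$ \cite[\S8.6]{Kac} gives
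\[
\begin{array}{lll}
{\bf E}_7:& t_2\in\{133,25,5,-7\},& t_3\in\{133,52,34,7,-2\},\\
{\bf E}_8:& t_2\in\{248,24,-8\},& t_3\in\{248,77,14,5,-4\}.
\end{array}
\]
In ${\bf E}_8$, the value $t_3=-4$ occurs only when the fixed algebra of $g_3$ is $\mathfrak{sl}_9$.

For ${\bf G}_2$, ${\bf F}_4$ and ${\bf E}_6$, Serre's bound gives $12\varphi(e)\le28$, $80$ and $99$, respectively. By Proposition~\ref{general}, $\kappa\le3$, $8$ and $11$.

Let $\g={\bf E}_7$. If $t_3\ge7$, then $3t_6+t_3+3t_4\ge-35$. If $t_3=-2$, then $t_6$ is even and not divisible by $3$. Hence $t_6\ge-4$, and the same inequality holds. Thus $\varphi(e)\le14$ and $\kappa\le17$.

Let $\g={\bf E}_8$. Then $3t_6+t_3+3t_4\ge-52$, and equality requires $t_6=-8$ and $t_3=-4$. Suppose these values occur. The congruence modulo $3$ forces $t_2=-8$, so the fixed algebra of $g_6$ has dimension $(248+2t_6+2t_3+t_2)/6=36$. But this is the fixed algebra of the inner automorphism $g_2$ of $\mathfrak{sl}_9$, whose order divides $2$. Its dimension is therefore at least $4^2+5^2-1=40$, a contradiction. Thus $\varphi(e)<25$ and $\kappa\le28$.

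\medskip
In every case the upper bound agrees with the example from section 2. We have proved the following.

\begin{theorem}\label{MAIN}
{\sf 1.} Let $\g$ be $\gl_n$ or a simple Lie algebra, over an algebraically closed field of characteristic zero. Then $\kappa(\g)$ is the maximum of
\[
\tfrac12\rk\g+\dim\g(1)-\tfrac12\dim\g(0)
\]
over the gradings \eqref{gradings}, and it has the following values:
\[
\begin{array}{c|cccccccc}
\g&\gl_n,\ \mathfrak{sl}_n&{\bf B}_n,\ {\bf C}_n&{\bf D}_n&{\bf G}_2&{\bf F}_4&{\bf E}_6&{\bf E}_7&{\bf E}_8\\ \hline
\kappa\rule{0pt}{3.5ex}&\fl{\frac{n(n+6)}{12}}&\fl{\frac{n(n+5)}6}&\fl{\frac{n(n+4)}6}&3&8&11&17&28
\end{array}
\]
{\sf 2.} The formula for $\gl_n$ holds for all $n$ in every characteristic $p\ge7$.
\end{theorem}

\section{Some complements}

\subs{The modality of Borel subgroups}
Let $G$ be semisimple and $\operatorname{char}\Bbbk=0$. Projecting commuting pairs to the first factor, we see that $\md(U:\uu)=\kappa(\g)$, and that $\md(B:\uu)=\dim\C'-\dim\mathfrak b$, where
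\[
\C'=\{(x,y)\in\uu\times\mathfrak b\mid[x,y]=0\}.
\]
The two modalities are known to differ by the rank \cite{GMR}. Theorem~\ref{MAIN} gives a short proof of this, together with the values.

\begin{cor}\label{borel}
We have $\md(B:\uu)=\kappa(\g)-\rk\g$. For the simple algebras this number is
\[
\begin{array}{cccccccc}
{\bf A}_n&{\bf B}_n,\ {\bf C}_n&{\bf D}_n&{\bf G}_2&{\bf F}_4&{\bf E}_6&{\bf E}_7&{\bf E}_8\\ \hline
\rule{0pt}{3.5ex}\fl{\frac{n^2-4n+7}{12}}&\fl{\frac{n(n-1)}6}&\fl{\frac{n(n-2)}6}&1&4&5&10&20
\end{array}
\]
\end{cor}

\begin{proof}
Since $\C(\uu)\subset\C'$, it suffices to prove that $\dim\C'\le\dim\uu+\kappa(\g)$.

Let $\mathfrak l$ be a Levi subalgebra with centre of dimension $c$. We first show that $\kappa(\mathfrak l)+c\le\kappa(\g)$. We may assume that $\mathfrak l$ is standard. Both $\kappa$ and $\psi$ are additive over simple ideals, so by Theorem~\ref{MAIN} there is a grading of $\mathfrak l$ with $\psi=\kappa(\mathfrak l)$. Extend it to $\g$ by giving degree $1$ to the remaining $c$ simple roots. The part of degree $0$ does not change, while the part of degree $1$ gains at least $c$ dimensions. The inequality follows from \eqref{gradings}.

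Now let $(x,y)\in\C'$. After conjugation by $U$, the semisimple part $y_s$ lies in $\mathfrak t$. Its centralizer $\mathfrak l$ is one of finitely many Levi subalgebras containing $\mathfrak t$. The element $y_s$ is central in $\mathfrak l$, and $(x,y-y_s)\in\C(\uu\cap\mathfrak l)$. Hence the pairs leading to a given $\mathfrak l$ form a set of dimension at most
\[
\dim\uu-\dim(\uu\cap\mathfrak l)+c+\dim\C(\uu\cap\mathfrak l)=\dim\uu+c+\kappa(\mathfrak l)\le\dim\uu+\kappa(\g).\qedhere
\]
\end{proof}

\subs{Conjugacy classes of unitriangular matrices}
Let $\g=\gl_n$. Then $U_n(q)=1+\uu(\mathbb F_q)$, and $1+x$ commutes with $1+y$ exactly when $[x,y]=0$. By Burnside's lemma,
\[
k(U_n(q))=q^{-\dim\uu}\,\#\,\C(\uu)(\mathbb F_q).
\]

\begin{cor}\label{higman}
Let $q$ be a power of a prime $p\ge7$. Then for all $n$,
\[
q^{\fl{n(n+6)/12}}\ \le\ k(U_n(q))\ \le\ 2^{\binom{n-1}2}\,q^{\fl{n(n+6)/12}} .
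\]
In particular, for every $n$ for which $k(U_n(q))$ is a polynomial in $q$, this polynomial has degree $\fl{n(n+6)/12}$.
\end{cor}

\begin{proof}
Take the grading of Proposition~\ref{exA}. For each $x\in\g({\ge}1)$, the kernel of $\ad x:\g({\ge}1)\to\g({\ge}2)$ has dimension at least $\dim\g(1)$. This gives the lower bound.

The variety $\C(\uu)$ is defined by $\binom{n-1}2$ quadratic equations. By B\'ezout's inequality, the degrees of its irreducible components add up to at most $2^{\binom{n-1}2}$. An irreducible affine variety of dimension $d$ and degree $\delta$ has at most $\delta q^d$ points with coordinates in $\mathbb F_q$. This follows by induction on $d$, on cutting with the $q$ level sets of a non-constant coordinate. The upper bound now follows from Theorem~\ref{MAIN}(2).
\end{proof}

\subs{What is not proved}
The argument in \eqref{caseA} divides by $2$, $3$ and $5$, and in these three characteristics we obtain only the lower bound. For a fixed $q$ of characteristic at least $7$, Corollary~\ref{higman} gives
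\[
\frac1{12}\le\liminf_{n\to\infty}\frac{\log_qk(U_n(q))}{n^2}\le\limsup_{n\to\infty}\frac{\log_qk(U_n(q))}{n^2}\le\frac1{12}+\frac1{2\log_2q}.
\]
This improves on the constant $7/64$ once $q>2^{20}$, and it shows that $1/12$ is the correct constant as $q\to\infty$. It does not show that the limit equals $1/12$ for each individual $q$. The obstacle is that a pencil over a small field need not have a rational member in its largest orbit. Finally, we make no claim about Higman's conjecture that $k(U_n(q))$ is always a polynomial in $q$.

\end{document}
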